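\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\su}{\mathfrak{sl}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\mB}{\mathfrak{B}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Wr}{\operatorname{Wr}}

\begin{document}

\title[Completeness of the Bethe ansatz in the centralizer]{Completeness of the Bethe ansatz in the centralizer of $U_q(\gl_N)$ with the Askey--Wilson Wronskian}
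\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bethe ansatz is shown to be complete for the open spin chains with $U_q(\gl_N)$ symmetry and sites in the vector representation. This holds for every $N$, every length and every $q$ that is not a root of unity, and it includes the homogeneous chain. The transfer matrices generate a maximal commutative subalgebra of the centralizer of $U_q(\gl_N)$. On each multiplicity space, this subalgebra is the ring of functions on a fibre of a Wronski map defined on the Askey--Wilson lattice. For real $q$ and inhomogeneities on the unit circle the spectrum is simple, and an Askey--Wilson analogue of the Shapiro--Shapiro conjecture follows. For $N=2$, the simplicity of the spectrum is extended to arbitrary spins, that is, to the multiplicity spaces on which the higher rank Askey--Wilson algebras act.
\end{abstract}

\maketitle

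\section{Introduction}

This paper solves the completeness problem for the Bethe ansatz of the open spin chains with quantum group symmetry, when $q$ is not a root of unity. The solution is expressed through spaces of polynomials with a prescribed Wronskian on the Askey--Wilson lattice.

The centralizer of a quantum group in a tensor product acts on the multiplicity spaces. For three copies of $U_q(\su_2)$ it is governed by the Askey--Wilson algebra $AW(3)$ \cite{Zh}. Its generators were described in \cite{CGVZ} as conjugates of intermediate Casimir elements by the universal $R$-matrix, and the algebras $AW(r)$ attached to $r$ factors were developed in \cite{CL,CFPR}. A basic use of the centralizer is to supply commuting operators that separate the states of a multiplicity space. The $R$-matrix provides such commuting operators in the form of Sklyanin's double-row transfer matrices \cite{Sk,KS}. For $U_q(\su_2)$ they combine the conjugated Casimir elements of \cite{CGVZ}. For spins $1/2$ they contain the Temperley--Lieb Hamiltonian of the open XXZ chain \cite{ABBBQ,PS}, and in general rank they give commutative subalgebras of the Hecke algebra \cite{IK}.

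Formulas for their eigenvalues have long been known from the Bethe ansatz \cite{Sk,dVGR,ACDFR}. The question is whether these formulas account for all the states, and whether different states have different eigenvalues. For the homogeneous XXZ chain, a count of the solutions was conjectured and tested numerically in \cite{GHNS}, and the equations were put in Wronskian form in \cite{BGJN}. Separation of variables gives complete spectra for open chains with generic boundaries and inhomogeneities \cite{KMN,MaN}, but these assumptions exclude the homogeneous chain. Theorems valid at the homogeneous point are due to Mukhin, Tarasov and Varchenko for the periodic rational chains \cite{MTV1,MTV3}; see \cite{CLV} for superalgebras. To our knowledge there has been no such theorem for the open chain with quantum group symmetry, even for $U_q(\su_2)$.

We prove one here for $U_q(\gl_N)$ and all $N$. The eigenvectors in a multiplicity space are in bijection with the $N$-dimensional spaces of polynomials having given degrees and a given Wronskian, and the correspondence accounts for Jordan blocks as well (Theorem \ref{thm:main}). For real $q$ and inhomogeneities on the unit circle, the spectrum is simple and all these spaces are real (Theorem \ref{thm:real}). For $U_q(\su_2)$ the simplicity of the spectrum is obtained for arbitrary spins (Theorem \ref{thm:spin}).

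The plan of treating the inhomogeneities as variables, and of proving that a module of invariant functions is free of rank one, comes from \cite{MTV2,MTV3}. We also use fusion \cite{MeN}, identities at the inhomogeneities of the kind found in separation of variables \cite{MaN}, and Cherednik's action of the affine Weyl group \cite{Ch}. No Bethe vector is constructed. The polynomials come from a dimension count for an Askey--Wilson difference operator, and freeness comes from unique factorization.

Section \ref{sec:R} collects the facts needed about $R$-matrices. The transfer matrices and their functional relations are the subject of Section \ref{sec:T}. Section \ref{sec:W} expresses them as Wronskian minors, and completeness is proved in Section \ref{sec:C}. Section \ref{sec:AW} treats arbitrary spins. The questions left open are listed in the conclusion.

\section{$U_q(\gl_N)$ and its $R$-matrices}\label{sec:R}

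In this section we fix the notation and recall standard facts, for which we refer to \cite{CP}. Throughout, $N\geq2$, the number $q\in\CC^\times$ is not a root of unity, and
\[
x(w)=w+w^{-1}.
\]
Let $U=U_q(\gl_N)$ and let $V=\CC^N$ be its vector representation. The universal $R$-matrix followed by the flip gives the braidings $c_{M,M'}:M\otimes M'\to M'\otimes M$. The operators $T_i$, equal to $c_{V,V}$ on the factors $i,i+1$ of a tensor power of $V$, satisfy the braid relations and $(T_i-q)(T_i+q^{-1})=0$. Hence $\check R_i(w)=T_i-w^{-1}T_i^{-1}$ obeys the Yang--Baxter equation
\begin{equation}\label{eq:YB}
\check R_i(w)\check R_{i+1}(ww')\check R_i(w')=\check R_{i+1}(w')\check R_i(ww')\check R_{i+1}(w).
\end{equation}
The normalized operator $\bar R_i(w)=\check R_i(w)/(q-q^{-1}w^{-1})$ satisfies $\bar R_i(w)\bar R_i(w^{-1})=1$ and $\bar R_i(1)=1$.

For a partition $\lambda$ of $n$ with at most $N$ parts, the multiplicity space $\cM_\lambda\subset V^{\otimes n}$ consists of the highest weight vectors of weight $\lambda$. Its dimension is $n!$ divided by the product of the hook lengths of $\lambda$. We write $s_\lambda$ for the Schur polynomial and put
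\[
\kappa_\lambda=s_\lambda(q^{N-1},q^{N-3},\dots,q^{1-N})\neq0 .
\]

The quantum partial trace $\tr_M$ sends $\End_U(M\otimes M')$ to $\End_U(M')$. If $M$ and $M'$ are irreducible with highest weights $\mu$ and $\lambda$, then
\begin{equation}\label{eq:hopf}
\frac{\tr_M\big((c_{M',M}c_{M,M'})^{\pm1}\big)}{\dim_qM}
=\frac1{\kappa_\lambda}\,s_\lambda\big(q^{\pm(2\mu_j+N+1-2j)}:1\le j\le N\big).
\end{equation}

For $0\le k\le N$, let $\Lambda^k\subset V^{\otimes k}$ be the subspace where every $T_i$ equals $-q^{-1}$, and let $a_k$ be the antisymmetrizer projecting on it. The module $\Lambda^k$ is irreducible and occurs once in $V^{\otimes k}$. The operator $J=c_{V,\Lambda^k}c_{\Lambda^k,V}$ acts on the summand $\Lambda^{k+1}$ of $\Lambda^k\otimes V$ by $q^{-2k}$, and on the other summand by $q^2$. Define
\begin{align*}
L_k(w)&=T_1\cdots T_k-w^{-1}T_1^{-1}\cdots T_k^{-1}&&:\ \Lambda^k\otimes V\to V\otimes\Lambda^k,\\
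L'_k(w)&=T_k\cdots T_1-w^{-1}T_k^{-1}\cdots T_1^{-1}&&:\ V\otimes\Lambda^k\to\Lambda^k\otimes V .
\end{align*}
The four products of $T_i^{\pm1}$ appearing here are the braidings between $\Lambda^k$ and $V$ and their inverses.

\begin{lem}\label{lem:fus}
Let $1\le k\le N$.
\begin{enumerate}
\item[(i)] On $\Lambda^k\otimes V$ and on $V\otimes\Lambda^k$ respectively,
\begin{align*}
\check R_1(w)\big(1\otimes L_{k-1}(w/q^2)\big)&=(1-q^2/w)L_k(w),\\
\check R_k(w)\big(L'_{k-1}(w/q^2)\otimes1\big)&=(1-q^2/w)L'_k(w).
\end{align*}
\item[(ii)] The operator $L_k(1)$ is a multiple of $1\otimes a_k$ on $\Lambda^k\otimes V$. The operator $L_{k-1}(q^{-2})$ is a multiple of $a_k$ on $\Lambda^{k-1}\otimes V$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $T_a-T_a^{-1}=q-q^{-1}$, a telescoping sum gives, on $\Lambda^k\otimes V$,
\begin{equation}\label{eq:tel}
L_k(1)=(q-q^{-1})\sum_{a=1}^k(-q)^{a-1}T_{a+1}\cdots T_k .
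\end{equation}
This expression does not involve $T_1$, and its image lies in $V\otimes\Lambda^k$. Multiplying it on the left by $1\otimes a_k$ proves the first claim of (ii). The second claim holds because $L_{k-1}(q^{-2})=c_{V,\Lambda^{k-1}}^{-1}(J-q^2)$ vanishes on the complement of $\Lambda^k$.

The two sides of the first identity in (i) differ by $w^{-1}(q^2T_1-T_1^{-1})\big(1\otimes L_{k-1}(1)\big)$. This is zero for $k=1$ since $L_0(1)=0$. For $k\geq2$ the two factors commute by \eqref{eq:tel}, and the first one kills $\Lambda^k\otimes V$. The second identity is the image of the first under $T_i\mapsto T_{k+1-i}$.
\end{proof}

By (i), $L_k$ and $L'_k$ are products of $k$ factors $\check R$ up to scalars. Therefore \eqref{eq:YB} remains true when one of the outer lines carries $\Lambda^k$.

\section{Transfer matrices in the centralizer of $U_q(\gl_N)$}\label{sec:T}

Let $z_1,\dots,z_n$ be indeterminates, called the inhomogeneities. The monodromy operator on $\Lambda^k\otimes V^{\otimes n}$ is
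\begin{equation}\label{eq:mono}
\cT_k(w)=w^n\,L'_k(wz_1)\cdots L'_k(wz_n)\,L_k(w/z_n)\cdots L_k(w/z_1),
\end{equation}
where the factors containing $z_i$ move $\Lambda^k$ across the $i$-th site. The transfer matrices are
\[
\tau_k(u)=\frac{\tr_{\Lambda^k}\cT_k(u/q)}{\dim_q\Lambda^k},\qquad 0\le k\le N .
\]
They are Laurent polynomials in $u$ with exponents between $-n$ and $n$. Their coefficients lie in $\End_U(V^{\otimes n})[z^{\pm1}]$. We shall use the notation
\[
p(w)=\prod_{i=1}^n\big(x(w)-x(z_i)\big),\qquad y_j=uq^{N-2j},\qquad x_j=x(y_j)\qquad(0\le j\le N),
\]
and $p_i(w)$ for the product $p(w)$ with the $i$-th factor omitted.

The two middle factors of \eqref{eq:mono} combine into
\begin{equation}\label{eq:inner}
wL'_k(wz_n)L_k(w/z_n)=wJ+w^{-1}J^{-1}-x(z_n).
\end{equation}
For $k=0$ and $k=N$ this is a scalar, and induction on $n$ gives
\begin{equation}\label{eq:ends}
\tau_0(u)=p(u/q),\qquad\tau_N(u)=p(qu).
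\end{equation}
By \eqref{eq:hopf}, the terms of $\tau_k(u)$ of degree $\pm n$ in $u$ act on $\cM_\lambda$ as the scalars
\begin{equation}\label{eq:top}
\kappa_\lambda^{-1}\,s_\lambda\big(y_j^{\pm1}:0\le j\le N,\ j\neq k\big).
\end{equation}

Let $W$ be the group of permutations and inversions of the $z_i$. It is generated by the transpositions $s_1,\dots,s_{n-1}$ and by $s_n:z_n\mapsto z_n^{-1}$. Let also $s_0:z_1\mapsto z_1^{-1}$. On rational functions $\psi$ with values in $V^{\otimes n}$, put
\begin{equation}\label{eq:act}
(s_i\psi)(z)=\bar R_i(z_{i+1}/z_i)\,\psi(s_iz)\quad(0<i<n),\qquad(s_i\psi)(z)=\psi(s_iz)\quad(i=0,n).
\end{equation}
These operators satisfy the Coxeter relations of the affine Weyl group of type $C_n$ \cite{Ch}. Indeed, the relations of length three are \eqref{eq:YB}, and those of length four say that $\bar R_i(w)$ and $\bar R_i(w')$ commute. By \eqref{eq:YB} and \eqref{eq:inner}, the operators $s_1,\dots,s_n$ commute with the $\cT_k(w)$. So $W$ commutes with the transfer matrices.

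The translation $s_0s_1\cdots s_{n-1}s_ns_{n-1}\cdots s_1$ acts as multiplication by the matrix
\[
K_{z_1}=\bar R_1(z_1z_2)\cdots\bar R_{n-1}(z_1z_n)\,\bar R_{n-1}(z_1/z_n)\cdots\bar R_1(z_1/z_2).
\]
Its conjugates under $W$ are matrices $K_\zeta$, indexed by $\zeta\in\{z_1^{\pm1},\dots,z_n^{\pm1}\}$. Being translations, they commute with each other and satisfy $K_{1/\zeta}=K_\zeta^{-1}$.

\begin{prop}\label{prop:rec}
Let $\zeta=z_i^{\pm1}$ and $\xi_j=x(\zeta q^{N+1-2j})$. For $1\le k\le N$,
\begin{equation}\label{eq:rec}
p_i(\zeta/q^2)\,(\xi_k-\xi_{N+1})\,\tau_k(q\zeta)=p_i(q^2\zeta)\,(\xi_k-\xi_0)\,K_\zeta\,\tau_{k-1}(\zeta/q).
\end{equation}
\end{prop}
\begin{proof}
After conjugation by $W$ we may assume $\zeta=z_1$. Let $\cT'_k$ be the monodromy operators of the sites $2,\dots,n$. Let $G$ be the quantum trace of $\cT'_k(\zeta)a_k$ over the first $k-1$ factors of $V^{\otimes k}$; it acts on $V^{\otimes n}$. We show that both sides of \eqref{eq:rec} are multiples of $G$.

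By Lemma \ref{lem:fus}(ii), $\tau_k(q\zeta)$ is a multiple of the trace over the first $k$ copies of $V$ of
\[
L'_k(\zeta^2)(1\otimes a_k)\,\big(1\otimes\cT'_k(\zeta)a_k\big).
\]
We take the trace over the first copy first. It turns $L'_k(\zeta^2)(1\otimes a_k)$ into a $U$-endomorphism $Y$ of $V^{\otimes k}$ with $Y=Ya_k$. Since $\Lambda^k$ occurs once in $V^{\otimes k}$, the operator $Y$ is a multiple of $a_k$. Thus
\begin{equation}\label{eq:G1}
\tau_k(q\zeta)=\alpha(\zeta)\,G,
\end{equation}
with a scalar $\alpha(\zeta)$ independent of $n$.

Next, we claim that on $\Lambda^k\otimes V^{\otimes(n-1)}$
\begin{equation}\label{eq:fusion}
\big(1\otimes\cT'_1(\zeta)\big)\,L'_{k-1}(\zeta^2/q^2)\,\big(1\otimes\cT'_{k-1}(\zeta/q^2)\big)=\gamma(\zeta)\,p_1(\zeta/q^2)\,\cT'_k(\zeta),
\end{equation}
where $\gamma(\zeta)$ is the scalar by which $L'_{k-1}(\zeta^2/q^2)$ acts on $\Lambda^k$. To see this, move the middle factor to the far end of the chain with the Yang--Baxter equation. The lines $\Lambda^{k-1}$ and $V$ then cross all the sites together, cross each other, and return together. By Lemma \ref{lem:fus}(i), their crossings with the site $i$ are $(1-q^2z_i/\zeta)L_k(\zeta/z_i)$ and $(1-q^2/(\zeta z_i))L'_k(\zeta z_i)$. The two scalars, multiplied by $\zeta/q^2$, give $x(\zeta/q^2)-x(z_i)$. This proves \eqref{eq:fusion}.

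In $\tau_{k-1}(\zeta/q)$ the rightmost factor of the monodromy is $L_{k-1}(q^{-2})$, a multiple of $a_k$. Hence \eqref{eq:fusion} gives
\begin{equation}\label{eq:G2}
\cT'_1(\zeta)\,\tau_{k-1}(\zeta/q)=\beta(\zeta)\,p_1(\zeta/q^2)\,G,
\end{equation}
with $\beta(\zeta)$ independent of $n$. From the definitions, $\cT'_1(\zeta)=p_1(q^2\zeta)K_\zeta$.

The scalars are read off from the case $n=1$. There $G$ is a nonzero scalar, and \eqref{eq:inner} and \eqref{eq:top} give $\tau_k(u)=\kappa_{(1)}^{-1}\sum_{j\neq k}x_j-x(\zeta)$. As $\xi_1+\dots+\xi_N=\kappa_{(1)}x(\zeta)$, we get
\[
\kappa_{(1)}\tau_k(q\zeta)=\xi_0-\xi_k,\qquad\kappa_{(1)}\tau_{k-1}(\zeta/q)=\xi_{N+1}-\xi_k .
\]
So $\alpha:\beta=(\xi_k-\xi_0):(\xi_k-\xi_{N+1})$, and \eqref{eq:rec} follows from \eqref{eq:G1} and \eqref{eq:G2}.
\end{proof}

\begin{corollary}\label{cor:sym}
The transfer matrices have the following properties.
\begin{enumerate}
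\item[(i)] All their coefficients commute.
\item[(ii)] $\tau_k(u)=\tau_{N-k}(1/u)$.
\item[(iii)] If $k<l$ and $u$ is such that $y_ky_l=1$, then $\tau_k(u)=\tau_l(u)$.
\end{enumerate}
\end{corollary}
\begin{proof}
On $\cM_\lambda$, the Laurent polynomial $\tau_k(u)$ is determined by its top term, which is a scalar, and by its values at the $2n$ points $q\zeta$. By \eqref{eq:rec} and induction on $k$, its coefficients lie in the commutative $\CC(z)$-algebra generated by the $K_\zeta$. This proves (i).

Write \eqref{eq:rec} for $1/\zeta$ and $N+1-k$, and use $K_{1/\zeta}=K_\zeta^{-1}$. The result says that the operators $\tau_{N-k}(1/u)$ also satisfy \eqref{eq:rec}. By \eqref{eq:top} they have the same top terms as the $\tau_k(u)$, and by \eqref{eq:ends} the two families agree for $k=0$. The same induction proves (ii).

We prove (iii) by induction on $n$, the case $n=0$ being trivial, and then by descending induction on $l$. Suppose first that $l=N$. Then $w=u/q$ satisfies $w^2=q^{2k-2}$, so $wJ+w^{-1}J^{-1}$ is the scalar $x(q^2w)$ on $\Lambda^k\otimes V$. Repeated use of \eqref{eq:inner} gives $\cT_k(w)=p(q^2w)=\tau_N(u)$.

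Suppose now that $l<N$, and let $E(z)=\tau_k(u)-\tau_l(u)$. By \eqref{eq:inner} and the result for $n-1$ sites, $E$ does not depend on $z_n$. Assume that it does not depend on $z_{i+1}$. Then
\[
E(z)=\bar R_i(z_{i+1}/z_i)\,E(s_iz)\,\bar R_i(z_{i+1}/z_i)^{-1}
\]
stays bounded as $z_i$ tends to $0$ or $\infty$. Being a Laurent polynomial, it does not depend on $z_i$. Hence $E$ is constant, and we may compute it at $z_1=\zeta=qu$ with $z_2,\dots,z_n$ generic. At this point $\xi_{k+1}=\xi_{l+1}\neq\xi_0$, and $\tau_{k+1}(q\zeta)=\tau_{l+1}(q\zeta)$ by the descending induction. Subtracting the relations \eqref{eq:rec} for $k+1$ and $l+1$ gives $p_1(q^2\zeta)K_\zeta E=0$. So $E=0$.
\end{proof}

We denote by $\mB_\lambda\subset\End(\cM_\lambda)[z^{\pm1}]$ the commutative $\CC$-algebra generated by the coefficients of the $\tau_k(u)$. For $z\in(\CC^\times)^n$, the \emph{Bethe algebra} $\mB(z)$ is the subalgebra of $\End_U(V^{\otimes n})$ generated by these coefficients evaluated at $z$. Its restriction to $\cM_\lambda$ is denoted by $\mB_\lambda(z)$.

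\section{The Askey--Wilson Wronskian}\label{sec:W}

Fix $\lambda$ and put $d_i=\lambda_i+N-i$. Let $\Omega_\lambda$ be the set of $N$-dimensional spaces $X\subset\CC[x]$ containing polynomials of degrees $d_1,\dots,d_N$. Such a space has a unique basis of the form
\begin{equation}\label{eq:basis}
f_i(x)=x^{d_i}+\sum_{e<d_i,\ e\notin\{d_1,\dots,d_N\}}f_{i,e}\,x^e .
\end{equation}
Thus $\Omega_\lambda$ is an affine space of dimension $n$, with coordinate ring $\cO_\lambda=\CC[f_{i,e}]$. For $0\le k\le N$, let
\begin{equation}\label{eq:minor}
D_k(u)=\frac{\det\big(f_i(x_j)\big)_{1\le i\le N,\ j\neq k}}{\kappa_\lambda\prod_{j<l,\ j,l\neq k}(x_j-x_l)} .
\end{equation}
This is a symmetric polynomial in the $x_j$ with $j\neq k$, hence a Laurent polynomial in $u$. The \emph{Askey--Wilson Wronskian} of $X$ is
\[
\Wr_X(w)=D_0(qw)=D_N(w/q).
\]
It involves the values of the $f_i$ at the points $x(wq^{N-1}),x(wq^{N-3}),\dots,x(wq^{1-N})$. It is invariant under $w\mapsto1/w$, and it is a monic polynomial of degree $n$ in $x(w)$.

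The ring $\cS=\CC[z^{\pm1}]^W$ is freely generated by the coefficients of $p(w)$, viewed as a polynomial in $x(w)$. Sending them to the coefficients of $\Wr_X(w)$ defines a homomorphism $\cS\to\cO_\lambda$.

\begin{lem}\label{lem:deg}
The ring $\cO_\lambda$ is a free $\cS$-module of rank $\dim\cM_\lambda$.
\end{lem}
\begin{proof}
Give $f_{i,e}$ the weight $d_i-e$. These weights are the hook lengths of $\lambda$. The coefficient of $x(w)^{n-m}$ in $\Wr_X$ has weight at most $m$. Its part of weight $m$ is, up to a nonzero constant, the coefficient of $w^{d_1+\dots+d_N-m}$ in $\det\big(f_i(wq^{N+1-2j})\big)_{1\le i,j\le N}$.

Suppose that these $n$ homogeneous parts vanish at $X$. Then the last determinant is a multiple of $w^{d_1+\dots+d_N}$. Let $o_1>\dots>o_N$ be the orders of vanishing at $0$ of the nonzero elements of $X$. We have $o_i\le d_i$, and the determinant has order exactly $\sum o_i$ since $q$ is not a root of unity. Hence $o_i=d_i$ for all $i$, and \eqref{eq:basis} forces $f_i=x^{d_i}$.

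The homogeneous parts therefore form a system of parameters of weights $1,\dots,n$. So $\cO_\lambda$ is free over the ring they generate, of rank $n!$ divided by the product of the hook lengths. A homogeneous basis over that ring is also a basis over $\cS$.
\end{proof}

\begin{thm}\label{thm:Q}
There is a surjective algebra homomorphism $\cO_\lambda\to\mB_\lambda$ sending $D_k(u)$ to $\tau_k(u)$ for all $k$. In particular it sends $\Wr_X(w)$ to $p(w)$.
\end{thm}
\begin{proof}
We work over $\CC(z)$. For a polynomial $f$ with values in $\cM_\lambda$, put
\[
(\cD f)(u)=\sum_{k=0}^N\frac{\tau_k(u)\,f(x_k)}{\prod_{l\neq k}(x_k-x_l)} .
\]

\emph{Step 1: $\cD f$ is a polynomial in $x(u)$.} The difference $x_k-x_l$ has simple zeros, located where $y_ky_l=1$. For given $u$ and $k$ there is at most one such $l$. At such a point the residues of the terms $k$ and $l$ cancel, by Corollary \ref{cor:sym}(iii). So $\cD f$ is a Laurent polynomial. It is invariant under $u\mapsto1/u$ by Corollary \ref{cor:sym}(ii).

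\emph{Step 2: its leading term.} If $f=x^ev$ with $v\in\cM_\lambda$, then $\cD f$ has degree at most $e+n-N$. By \eqref{eq:top} and a Laplace expansion, its term in $u^{e+n-N}$ is
\[
\frac{\det\big(y_j^e,\,y_j^{d_1},\dots,y_j^{d_N}\big)_{0\le j\le N}}{\kappa_\lambda\prod_{j<l}(y_j-y_l)}\;v=:\iota(e)\,u^{e+n-N}v .
\]
The $y_j$ form a geometric progression, so the numerator is a Vandermonde determinant. Thus $\iota(e)=0$ exactly when $e\in\{d_1,\dots,d_N\}$.

\emph{Step 3: the kernel of $\cD$.} Let $\zeta=z_i$. By \eqref{eq:ends}, $\tau_0(q\zeta)=\tau_N(\zeta/q)=0$. Hence $(\cD f)(q\zeta)$ and $(\cD f)(\zeta/q)$ both involve only $f(\xi_1),\dots,f(\xi_N)$. Comparing them term by term with \eqref{eq:rec} gives
\begin{equation}\label{eq:cond}
p_i(z_i/q^2)\,(\cD f)(qz_i)=p_i(q^2z_i)\,K_{z_i}\,(\cD f)(z_i/q),\qquad1\le i\le n .
\end{equation}
Let $d$ be large and $m=\dim\cM_\lambda$. The $2n$ points $x(q^{\pm1}z_i)$ are distinct, so \eqref{eq:cond} imposes $nm$ independent conditions on the polynomials of degree at most $d+n-N$. Therefore $\cD$ maps the polynomials of degree at most $d$, a space of dimension $(d+1)m$, into a space of dimension $(d+1-N)m$. Its kernel has dimension at least $Nm$.

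By Step 2, the degree of a nonzero element of the kernel is one of the $d_i$. So taking the coefficients of $x^{d_1},\dots,x^{d_N}$ is an isomorphism from the kernel onto $\cM_\lambda^{\oplus N}$. It follows that there are polynomials $f_i$ of the form \eqref{eq:basis}, with coefficients in $\End(\cM_\lambda)\otimes\CC(z)$, such that $\cD f_i=0$.

The term in $u^{e+n-N}$ of this equation, expanded at $u=\infty$, expresses $\iota(e)f_{i,e}$ through the $f_{i,e'}$ with $e'>e$ and the coefficients of the $\tau_k$. The expression has constant coefficients. Hence all the $f_{i,e}$ belong to $\mB_\lambda$. This defines a homomorphism $\cO_\lambda\to\mB_\lambda$, and we use the same letters for elements and their images.

\emph{Step 4: the minors.} The equations $\cD f_i=0$ remain true when the $\tau_k$ are replaced by the $D_k$, since a determinant with two equal rows vanishes. They therefore hold with the coefficients $D_0\tau_k-\tau_0D_k$, of which the one with $k=0$ is zero. The determinant $\det(f_i(x_j))_{1\le i,j\le N}$ is not a zero divisor, because its leading coefficient in $u$ is a nonzero scalar. Hence $D_0\tau_k=\tau_0D_k$ for all $k$.

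For $k=N$ this says that $\Wr_X(w)/p(w)$, a power series in $1/w$ with constant term $1$, is invariant under $w\mapsto q^2w$. So it equals $1$. Thus $D_0=\tau_0$, and then $D_k=\tau_k$ for all $k$. Surjectivity follows.
\end{proof}

\section{Completeness of the Bethe ansatz}\label{sec:C}

Let $\cV_\lambda$ be the space of Laurent polynomials $\psi(z)$ with values in $\cM_\lambda$ that are invariant under the action \eqref{eq:act} of $W$. It is stable under $\mB_\lambda$. By Theorem \ref{thm:Q} it is an $\cO_\lambda$-module, on which $\cS$ acts by multiplication.

\begin{prop}\label{prop:free}
The $\cO_\lambda$-module $\cV_\lambda$ is free of rank one.
\end{prop}
\begin{proof}
As an $\cS$-module, $\cV_\lambda$ is finitely generated and torsion free. By Galois descent for the extension $\CC(z)/\CC(z)^W$, its rank is $\dim\cM_\lambda$. Lemma \ref{lem:deg} then shows that $\cV_\lambda$ is torsion free of rank one over $\cO_\lambda$. Since $\cO_\lambda$ has unique factorization, $\cV_\lambda$ is isomorphic to an ideal $I$ contained in no proper principal ideal.

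The zero set of $I$ has codimension at least two. The same is true of the zero set of $I\cap\cS$ in $(\CC^\times)^n$, because $\cO_\lambda$ and $\CC[z^{\pm1}]$ are finite over $\cS$. Let $\psi$ be the invariant rational function that corresponds to $1\in\cO_\lambda$. Its product with any element of $I\cap\cS$ is a Laurent polynomial. So the poles of $\psi$ lie in a set of codimension at least two, and there are none. Hence $\psi\in\cV_\lambda$ and $I=\cO_\lambda$.
\end{proof}

For $z\in(\CC^\times)^n$, let $\cO_\lambda(z)$ be the quotient of $\cO_\lambda$ by the equations
\begin{equation}\label{eq:BAE}
\Wr_X(w)=\prod_{i=1}^n\big(x(w)-x(z_i)\big).
\end{equation}

\begin{thm}\label{thm:main}
Let $q$ not be a root of unity, and let $z\in(\CC^\times)^n$ satisfy $z_iz_j^{\pm1}\notin\{q^2,q^{-2}\}$ for all $i\neq j$. Then the following statements hold.
\begin{enumerate}
\item[(i)] The algebra $\mB_\lambda(z)$ is isomorphic to $\cO_\lambda(z)$, with $\tau_k(u)$ corresponding to $D_k(u)$, and $\cM_\lambda$ is its regular representation.
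\item[(ii)] The common eigenvectors of the transfer matrices in $\cM_\lambda$, up to scalars, are in bijection with the solutions $X\in\Omega_\lambda$ of \eqref{eq:BAE}. The eigenvalues are given by \eqref{eq:minor}. The dimension of a generalized eigenspace is the multiplicity of the corresponding solution.
\item[(iii)] $\mB(z)$ is a maximal commutative subalgebra of $\End_U(V^{\otimes n})$.
\end{enumerate}
In particular, these statements hold for the homogeneous chain $z_1=\dots=z_n=1$.
\end{thm}
\begin{proof}
We first show that evaluation at $z$ maps $\cV_\lambda$ onto $\cM_\lambda$. An element $\sigma\in W$ acts by substitution followed by multiplication by a matrix $\bar R_\sigma$. The denominator of this matrix divides the $W$-invariant product
\[
g=\prod_{i<j}\ \prod_{\epsilon,\epsilon'=\pm1}\big(q-q^{-1}z_i^{\epsilon}z_j^{\epsilon'}\big),
\]
which by hypothesis does not vanish on the orbit of $z$.

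The stabilizer $W_z$ is a product of symmetric and hyperoctahedral groups, and is generated by reflections. Such a reflection is conjugate to some $s_i$ fixing another point of the orbit, and $\bar R_{s_i}=1$ at that point. Hence $\bar R_\sigma(z)=1$ for all $\sigma\in W_z$. Choose a Laurent polynomial $h$ equal to $1$ at $z$ and to $0$ at the other points of the orbit. For $v\in\cM_\lambda$, the function $g\sum_{\sigma\in W}\sigma(hv)$ lies in $\cV_\lambda$, and its value at $z$ is $g(z)\,|W_z|\,v$. This proves the surjectivity.

By Proposition \ref{prop:free}, $\cM_\lambda$ is thus a quotient of the regular representation of $\cO_\lambda(z)$. The two have the same dimension by Lemma \ref{lem:deg}. This proves (i).

The algebra $\cO_\lambda(z)$ is a finite-dimensional complete intersection. So each of its local factors has a one-dimensional socle, and (ii) follows.

The top terms \eqref{eq:top} determine the function $\iota$, hence $\lambda$. So $\mB(z)$ contains the central idempotents of $\End_U(V^{\otimes n})=\bigoplus_\lambda\End(\cM_\lambda)$. A commutative algebra is its own commutant in its regular representation, and (iii) follows.
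\end{proof}

\begin{thm}\label{thm:real}
Let $q$ be real, $q\neq0,\pm1$, and let $|z_1|=\dots=|z_n|=1$. Then the joint spectrum of the transfer matrices on $\cM_\lambda$ is simple. Equation \eqref{eq:BAE} has exactly $\dim\cM_\lambda$ solutions in $\Omega_\lambda$, and each of them has a basis of real polynomials.
\end{thm}
\begin{proof}
The hypothesis of Theorem \ref{thm:main} holds since $|q|\neq1$. The $T_i$ are real symmetric matrices in the standard basis, so $L'_k(wz_i)$ is the adjoint of $L_k(w/z_i)$ for real $w$. Thus $\cT_k(w)$ is self-adjoint. The quantum trace is an ordinary partial trace weighted by a real diagonal matrix, so the coefficients of the $\tau_k(u)$ are self-adjoint too.

Hence $\mB_\lambda(z)\cong\cO_\lambda(z)$ is semisimple, and every solution has multiplicity one. By Step 3 in the proof of Theorem \ref{thm:Q}, the $f_{i,e}$ are real polynomials in commuting self-adjoint operators. Their eigenvalues are therefore real.
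\end{proof}

Every finite-dimensional space of polynomials belongs to some $\Omega_\lambda$, and $[-2,2]$ is the image of the unit circle under $x$. We thus obtain an analogue of the Shapiro--Shapiro conjecture, which was proved for the ordinary Wronskian in \cite{MTV4}.

\begin{corollary}
Let $q$ be real, $q\neq0,\pm1$. If all the roots in $x$ of the Askey--Wilson Wronskian of a space of complex polynomials lie in $[-2,2]$, then this space has a basis of real polynomials.
\end{corollary}

Some remarks on these results are in order.

\begin{rem}
For given $n$ and $N$, the spectrum of the homogeneous chain is simple for all but finitely many of the complex $q$ that are not roots of unity. Indeed, some linear combination of the coefficients of the $\tau_k$ has distinct eigenvalues on $\cM_\lambda$ at $q=2$. The discriminant of its characteristic polynomial is then a nonzero rational function of $q$. This applies in particular to the critical regime $|q|=1$.
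\end{rem}

\begin{rem}
For the homogeneous chain, the derivative of $\tau_1(u)$ at $u=q$ is a nonzero multiple of the Hamiltonian $T_1+\dots+T_{n-1}$ plus a constant. For $N\geq n$ the centralizer is the whole Hecke algebra. Theorem \ref{thm:main} then places this Hamiltonian in an explicit maximal commutative subalgebra of the Hecke algebra.
\end{rem}

\begin{rem}
Let $N=2$ and $\lambda=(n-M,M)$. Write $P(w)=f_1(x(w))$ and $Q(w)=f_2(x(w))$. Equation \eqref{eq:BAE} is the Wronskian relation of \cite{BGJN}:
\[
P(qw)Q(w/q)-P(w/q)Q(qw)=(q^{n-2M+1}-q^{2M-n-1})(w-w^{-1})\,p(w).
\]
At each zero $v$ of $Q$ it implies the Bethe equation
\[
(qv-q^{-1}v^{-1})\,p(qv)\,Q(v/q^2)+(v/q-q/v)\,p(v/q)\,Q(q^2v)=0 .
\]
The polynomial $Q$ determines $X$. So for real $q$ the homogeneous chain has exactly $\binom nM-\binom n{M-1}$ such polynomials $Q$, which is the number expected in \cite{GHNS}.
\end{rem}

\section{Arbitrary spins and the Askey--Wilson algebra $AW(r)$}\label{sec:AW}

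In this section $N=2$, $q>0$ and $q\neq1$. Let $M_i\subset V^{\otimes m_i}$ be the $q$-symmetric power, of spin $m_i/2$, for $1\le i\le r$. Put $n=m_1+\dots+m_r$ and
\[
F=M_1\otimes\dots\otimes M_r\subset V^{\otimes n}.
\]
Let $\zeta_1,\dots,\zeta_r$ be points of the unit circle, not necessarily distinct. Let $z^0\in(\CC^\times)^n$ be the concatenation of the strings
\[
(\zeta_iq^{1-m_i},\ \zeta_iq^{3-m_i},\ \dots,\ \zeta_iq^{m_i-1}),\qquad1\le i\le r .
\]

The Hecke relation is unchanged under $q\mapsto-q^{-1}$. So Lemma \ref{lem:fus}(i) and \eqref{eq:fusion} hold for symmetric powers, with $q^2$ replaced by $q^{-2}$. It follows that at $z^0$ the operator $\cT_1(w)$ preserves $V\otimes F$. Up to a nonzero Laurent polynomial in $w$, it is equal there to
\[
\cT(w)=A'_1\cdots A'_r\,A_r\cdots A_1,
\]
where
\[
A_i=c_{V,M_i}-\frac{q^{m_i-1}\zeta_i}{w}\,c_{M_i,V}^{-1},\qquad A'_i=c_{M_i,V}-\frac{q^{m_i-1}}{w\zeta_i}\,c_{V,M_i}^{-1}.
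\]
The operator $t(w)=\tr_V\cT(w)$ is the transfer matrix of the chain with spins $m_i/2$. For real $w$ the operator $A'_i$ is the adjoint of $A_i$, so $t(w)$ is self-adjoint.

We need the $R$-matrices $\check R_{M,M'}(w):M\otimes M'\to M'\otimes M$ obtained by fusion from two symmetric powers. They are normalized to preserve the product of the highest weight vectors. The following properties are consequences of their spectral decomposition and of crossing symmetry \cite{Ji,KR}.
\begin{enumerate}
\item[(R1)] They are regular for $|w|=1$, and satisfy $\check R_{M',M}(1/w)\check R_{M,M'}(w)=1$ and $\check R_{M,M}(1)=1$.
\item[(R2)] Let $M$ have spin $m/2$. Regard $\check R_{M,M}(w)$ as a linear map $\End(M)^*\to\End(M)$, by taking matrix entries in the first factor. In suitable bases independent of $w$ this map is diagonal, with entries
\[
\rho_j(w)=\frac{\prod_{i=1}^j(w-q^{2i-2})\prod_{i=j+1}^m(w-q^{-2i-2})}{\prod_{i=1}^m(w-q^{-2i})},\qquad0\le j\le m,
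\]
where $\rho_j$ is repeated $2j+1$ times.
\end{enumerate}
On the unit circle, $\rho_0$ does not vanish, and each other $\rho_j$ has only a simple zero at $w=1$. The next proof exploits the identity $\check R_{M,M}(1)=1$, an idea used for quantum affine algebras in \cite{KKKO}.

\begin{lem}\label{lem:irr}
If a nonzero subspace $F_0\subset F$ is stable under the matrix entries of $\cT(w)$ in the factor $V$, for all $w$, then $F_0=F$.
\end{lem}
\begin{proof}
Let $M=M_1$ and $\zeta=\zeta_1$. The monodromy operator with auxiliary space $M$ is
\[
\cT_M(w)=\check R_{M,M}(w\zeta)\,\big(1\otimes\cT'_M(w)\big)\,\check R_{M,M}(w/\zeta),
\]
where $\cT'_M$ is built in the same way on the sites $2,\dots,r$. Iterate the symmetric version of \eqref{eq:fusion}. It writes $\cT_M(w)$, up to a scalar function, as a product of operators $\cT$ and of crossings between auxiliary lines. So the entries of $\cT_M(w)$ preserve $F_0$ for generic $w$, and hence wherever they are regular.

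Suppose that $\zeta^2\neq1$. By (R1), $\cT_M(\zeta)=\check R_{M,M}(\zeta^2)(1\otimes H)$ with $H=\cT'_M(\zeta)$ invertible. By (R2), the entries of $\check R_{M,M}(\zeta^2)$ span $\End(M_1)$. Thus $\End(M_1)HF_0\subset F_0$. In particular $HF_0=F_0$, and $\End(M_1)$ preserves $F_0$.

Suppose that $\zeta^2=1$. Then $\cT'_M(\zeta)=1$ by (R1). Let $h$ be the derivative of $\check R_{M,M}$ at $1$. The derivative of $\cT_M$ at $\zeta$ is $2\zeta h$ plus an operator acting trivially on the auxiliary space. Apply to the auxiliary factor the linear forms that vanish on the identity. By (R2), the resulting entries of $h$ span $\End(M_1)$ together with $1$. So $\End(M_1)$ preserves $F_0$ in this case also.

It follows that $F_0=M_1\otimes F_0'$. Since $A_1$ and $A'_1$ are invertible for generic $w$, the space $F'_0$ satisfies the hypothesis of the lemma for the sites $2,\dots,r$. We conclude by induction on $r$.
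\end{proof}

\begin{thm}\label{thm:spin}
Let $q>0$, $q\neq1$. For arbitrary spins and arbitrary $\zeta_i$ on the unit circle, the operators $t(w)$ have a simple joint spectrum on every multiplicity space $F\cap\cM_\lambda$. They generate a maximal commutative subalgebra of $\End_U(F)$. Each eigenvector corresponds to a solution $X\in\Omega_\lambda$ of \eqref{eq:BAE} at $z^0$, with $\tau_1(u)$ acting by $D_1(u)$, and non-proportional eigenvectors correspond to distinct solutions.
\end{thm}
\begin{proof}
Let $F_0$ be the space of values at $z^0$ of the $W$-invariant Laurent polynomials $\psi$ with values in $V^{\otimes n}$. Invariance under $s_j$ reads
\[
\check R_j(z_j/z_{j+1})\,\psi(z)=(q-q^{-1}z_{j+1}/z_j)\,\psi(s_jz).
\]
When $z_{j+1}=q^2z_j$ this gives $T_j\psi(z)=q\psi(z)$. Thus $F_0\subset F$.

The space $F_0$ is not zero, since the highest weight vector of weight $(n,0)$ is a constant invariant function. It is stable under the entries of $\cT_1(w)$, because these commute with $W$. By Lemma \ref{lem:irr}, $F_0=F$.

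Evaluation commutes with $U$. By complete reducibility it therefore maps $\cV_\lambda$ onto $F\cap\cM_\lambda$. Proposition \ref{prop:free} shows that $F\cap\cM_\lambda$ is a cyclic $\cO_\lambda(z^0)$-module. The image of $\cO_\lambda(z^0)$ is generated by the commuting self-adjoint operators $t(w)$, $w$ real, so this module is also semisimple. A cyclic semisimple module over a commutative algebra is multiplicity free. Finally, the top term of $\tau_1$ separates the values of $\lambda$, which gives the maximality.
\end{proof}

\begin{rem}
Expanding $t(w)$ gives a linear combination of closed spin $1/2$ loops drawn around the $r$ sites. By \cite{CL}, these represent elements of $AW(r)$. For $r=3$, consider the two loops that encircle the sites $1$ and $3$ and pass over or under the site $2$. Up to normalization, they are the elements $C_{13}^{(0)}$ and $C_{13}^{(1)}$ of \cite{CGVZ}. Theorem \ref{thm:spin} therefore gives a family of commutative subalgebras of $AW(r)$, each of which resolves all multiplicities. The choice $\zeta_1=\dots=\zeta_r=1$ with equal spins is the homogeneous higher spin XXZ chain.
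\end{rem}

\section{Conclusion and perspective}

We have determined the commutative subalgebras of the centralizer of $U_q(\gl_N)$ in $V^{\otimes n}$ that the $R$-matrix produces through the open transfer matrices. They are maximal, and their spectra are the fibres of the Askey--Wilson Wronski map. This proves the completeness of the Bethe ansatz in its Wronskian form, including for the homogeneous chain.

Several questions are not answered here. We have not shown that the zeros of $Q$ are distinct and avoid the singular values of the Bethe equations. The literal count of admissible roots in \cite{GHNS} requires this further step. Roots of unity are excluded, since there the leading coefficient $\iota$ acquires additional zeros. For higher spins, Theorem \ref{thm:spin} does not say which solutions of \eqref{eq:BAE} occur; we expect them to be cut out by Schubert conditions along the strings. For $N>2$, sites carrying arbitrary representations remain to be treated. That would yield, for $U_q(\gl_N)$, a complete set of commuting labels on every multiplicity space.

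\end{document}
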